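\documentclass[12pt]{article}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}

{\theorembodyfont{\rm}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
}

\def\ra{\rightarrow}
\def\lg{{\langle}}
\def\rg{{\rangle}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\H{{\rm H}}
\def\cE{{\cal E}}
\def\cO{{\cal O}}
\def\cY{{\cal Y}}

\title{Density of rational points on elliptic surfaces \\
of geometric genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A variety over a number field $K$ has {\em potentially dense} rational
points if its points over some finite extension of $K$ are Zariski dense.
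Bogomolov and Tschinkel proved this property for K3 surfaces with an
elliptic fibration or with infinitely many automorphisms \cite{BT3}.
In the elliptic case, how much depends on the vanishing of the canonical
class? Campana's conjectures \cite{Ca} predict potential density for
every elliptic surface over $\P^1$ with at most two multiple fibers.
We show that the canonical class may indeed be positive, as long as the
geometric genus compensates for it.

Throughout, an {\em elliptic fibration} $\varphi:\cE\ra\P^1$ is a
relatively minimal fibration in curves of genus one on a smooth projective
surface with $\H^1(\cE,\cO)=0$. It need not have a section and it may have
multiple fibers. We write $F$ for the class of a fiber, ${\cal K}_{\cE}$
for the canonical class, and $\chi=\chi(\cO_{\cE})=p_g(\cE)+1$.

\noindent
Our main result is:

\begin{thm}\label{thm:main}
Let $\cE\ra\P^1$ be an elliptic fibration over a number field. Assume that
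there is a divisor $D$ on $\cE_{\C}$ with
$$
D\cdot F\ge 2\qquad\mbox{and}\qquad {\cal K}_{\cE}\cdot D\le p_g(\cE).
$$
Then rational points on $\cE$ are potentially dense.
\end{thm}

The hypothesis holds for every elliptic K3 surface and every Enriques
surface. These cases are the theorems of \cite{BT3} and \cite{BT1}, which we
quote. What we add are two classes of surfaces of Kodaira dimension one:
\begin{itemize}
\item $p_g=2$, no multiple fibers, and a section or a bisection;
\item $p_g=1$, exactly one double fiber, and a bisection.
\end{itemize}
No condition is imposed on the other singular fibers, the monodromy or the
Picard number. In terms of Weierstrass equations, the K3 theorem covers
coefficients of degrees up to $8$ and $12$. We obtain:

\begin{cor}\label{cor:weier}
Let $K$ be a number field and let $A,B\in K[t]$ satisfy $\deg A\le 12$,
$\deg B\le 18$ and $4A^3+27B^2\neq 0$. Then rational points on the surface
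$$
y^2=x^3+A(t)x+B(t)
$$
are potentially dense.
\end{cor}

\begin{rem}
The theorem of \cite{BT3} has since been developed in several directions.
K3 surfaces with two elliptic fibrations have the potential Hilbert
property \cite{GM}, there are $p$-adic density theorems for Kummer surfaces
\cite{KNS}, and there are analogues for Lagrangian fibrations \cite{Go}.
All of these concern Kodaira dimension zero. In Kodaira dimension one,
density is known when the surface is given with a suitable rational or
elliptic curve, such as a section of infinite order (cf.\ \cite{BT2}).
But a very general complex surface as in Corollary \ref{cor:weier} has
trivial Mordell--Weil group \cite{Cox}. By a theorem of Ulmer, its only
rational curves are the zero section and the singular fibers \cite{U}.
We know of no earlier proof of potential density for this family.
\end{rem}

The points will be produced, as in \cite{BT3}, from curves transversal to
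the fibration.

\begin{defn}
A {\em multisection} of degree $d$ is an irreducible curve
${\cal M}\subset\cE$ with ${\cal M}\cdot F=d>0$; it is a {\em bisection}
if $d=2$. Its genus is that of its normalization. A bisection is an
{\em $nt$-bisection} if the difference of its two points on the geometric
generic fiber has infinite order in the Jacobian.
\end{defn}

\begin{thm}\label{thm:bisection}
Let $\cE\ra\P^1$ be a complex elliptic fibration with $\chi\ge 2$, with
$k$ multiple fibers, and with a divisor of degree $2$ on the fibers.
Then for every $g\ge \chi+k-2$ there are infinitely many $nt$-bisections of
genus $g$ on $\cE$. If the fibration is defined over $\overline{\Q}$, then
infinitely many of them are defined over $\overline{\Q}$.
\end{thm}

In both new cases of Theorem \ref{thm:main} we may take $g=1$. For a K3
surface we may take $g=0$, and the spare unit of genus gives more than
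density of rational points:

\begin{thm}\label{thm:k3}
Let $S\ra\P^1$ be an elliptic K3 surface over a number field, with a
section or a bisection. Then
\begin{enumerate}
\item integral points on the complement of any given fiber are potentially
dense;
\item rational points are potentially dense on the pullback of $S$ by any
map $\P^1\ra\P^1$ of degree two defined over $\overline{\Q}$.
\end{enumerate}
\end{thm}

In \cite{BT3} a fibration is called {\em hyperbolic} if it has finitely
many multisections of genus $\le 1$, and {\em strongly hyperbolic} if it has
none. The existence of such fibrations without multiple fibers is left open
there. The next statement shows that, for fibrations with a section,
$p_g=2$ is exactly the last value for which multisections of genus $\le 1$
are always available.

\begin{thm}\label{thm:hyp}
For $p_g\ge 3$, the zero section is the only multisection of genus $\le 1$
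on a very general complex elliptic fibration with a section and geometric
genus $p_g$. For each such $p_g$ there are strongly hyperbolic fibrations
without multiple fibers.
\end{thm}

\begin{rem}
Theorem \ref{thm:hyp} limits the method; it does not contradict potential
density over number fields. We do not settle that question for general
fibrations with $p_g\ge 3$, or with $p_g=2$ and no multisection of degree
$\le 2$. We prove nothing new about K3 surfaces without elliptic
fibrations.
\end{rem}

Here is the idea of the proof of Theorem \ref{thm:bisection}. Bisections
of genus $g$ come from sections of quadratic twists of $\cE$ with $2g+2$
branch points. Such a twist has geometric genus $\chi+g$, so an integral
class must satisfy $\chi+g$ equations in order to be algebraic. We place
$k$ branch points under the multiple fibers and let the others move.
In Section 2 we show that each moving point contributes a tensor of rank
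exactly one to the derivative of the period map. This allows us to solve
the equations by M.~Green's argument for the density of Noether--Lefschetz
loci (\cite{CHM}, \S 5; for such loci in the moduli of elliptic surfaces
see \cite{Cox}). Section 3 contains the proofs of Theorems
\ref{thm:bisection} and \ref{thm:hyp}, and Section 4 the arithmetic
consequences.

\section{Quadratic twists}

In this section we work over $\C$. We fix $\cE$ and $g$ as in Theorem
\ref{thm:bisection} and put
$$
n=2g+2-k,\qquad p=\chi+g .
$$
The hypotheses say that $g\ge 0$ and
\begin{equation}\label{eqn:np}
n\ge p\ge 2 .
\end{equation}

\subsection{Generalities}

We use the following parts of Kodaira's theory (\cite{BHPV}, Chapter V;
\cite{FM}, Chapter I). Up to multiplicity, an elliptic fibration has the
same fiber types as its Jacobian, and only fibers of type $I_r$, $r\ge 0$,
can be multiple. The Euler numbers of the fibers add up to $12\chi$.
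If $m_1,\dots,m_k$ are the multiplicities of the multiple fibers, then
numerically
\begin{equation}\label{eqn:can}
{\cal K}_{\cE}\equiv
\Big(\chi-2+\sum_j\big(1-\tfrac{1}{m_j}\big)\Big)F .
\end{equation}
In the absence of multiple fibers, ${\cal K}_{\cE}=\varphi^*\cO(\chi-2)$.

\

A divisor of degree two presents the generic fiber of $\cE$ as a double
cover
$$
y^2=f(x,t),
$$
where $f\in\C[x,t]$ is a separable quartic in $x$ over $\C(t)$. We write
$\iota$ for the involution $y\mapsto -y$, both here and on the twists
below. It acts by $-1$ on the Jacobian.

Choose the coordinate $t$ so that the fiber over $\infty$ is smooth. Let
$\Sigma\subset\C$ be the set of points with a singular or multiple fiber,
and let $b_1,\dots,b_k\in\Sigma$ correspond to the multiple fibers. Denote
by ${\cal A}$ the set of $n$-tuples $a=(a_1,\dots,a_n)$ of distinct points
of $\C\setminus\Sigma$. For $a\in{\cal A}$ put
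$$
h_a(t)=\prod_{j=1}^k(t-b_j)\prod_{i=1}^n(t-a_i),
$$
and let $\varphi:Y_a\ra\P^1$ be the relatively minimal model of
$$
y^2=h_a(t)f(x,t).
$$

\begin{lm}\label{lm:inv}
The fibration $Y_a$ has no multiple fibers, and its fiber over each $a_i$
is of type $I_0^*$. We have $\chi(\cO_{Y_a})=p+1$ and
${\cal K}_{Y_a}=\varphi^*\cO(p-1)$. There is a class $\mu\in\H^2(Y_a,\Z)$
with $\mu\cdot F=1$.
\end{lm}

{\em Proof.}
Away from its zeros $h_a$ is locally a square. This includes $\infty$,
since $\deg h_a=2g+2$. Near such points $Y_a$ is isomorphic to $\cE$ and
has no multiple fiber. At a zero of $h_a$ the Jacobian of $\cE$ has type
$I_r$, with $r=0$ at the $a_i$. The Jacobian of $Y_a$ is its twist by
$h_a$, so it has type $I_r^*$. Hence the fiber of $Y_a$ is not multiple,
and its Euler number is $r+6$. Thus
$12\chi(\cO_{Y_a})=12\chi+6(2g+2)$, which gives the two formulas.

By Poincar\'e duality it remains to see that $F$ is primitive modulo
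torsion. Suppose that $F\equiv mG$ with $G$ integral and $m\ge 2$. Then $G$
is the class of a line bundle, and $G^2=G\cdot{\cal K}_{Y_a}=0$. By
Riemann--Roch, one of $G$ and ${\cal K}_{Y_a}-G$ is effective. An effective
divisor numerically proportional to $F$ is a sum of whole fibers, by
Zariski's lemma and because no fiber is multiple. So $G$ is numerically an
integral multiple of $F$, a contradiction.

\subsection{Deformation theory}

Fix $a^0\in{\cal A}$ and put $Y=Y_{a^0}$. Choose small disjoint discs
$\Delta_i\subset\C\setminus\Sigma$ centered at the $a_i^0$, and smaller
concentric discs $\Delta_i'$. The surfaces $Y_a$ with
$a\in T=\prod\Delta_i'$ have the following description.
\begin{itemize}
\item Outside the closures of the $\Delta_i'$, each function
$(t-a_i)/(t-a_i^0)$ has a single-valued square root equal to $1$ at
$\infty$. These roots identify $Y_a$ with $Y$ over that region.
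\item Over $\Delta_i$, take the smooth surface
$$
\{(e,w)\in\varphi^{-1}(\Delta_i)\times\C\ :\ w^2=\varphi(e)-a_i\}
\subset\cE\times\C .
$$
Blow up the four fixed points of $(e,w)\mapsto(\iota e,-w)$ and divide by
this involution. The result is the part of $Y_a$ over $\Delta_i$. The curve
$w=0$ gives the double component of the fiber $I_0^*$.
\end{itemize}
Both constructions are holomorphic in $a$. They define a smooth proper
family $\cY\ra T$ with a map $\varphi:\cY\ra\P^1$. We identify the
cohomology of all $Y_a$, $a\in T$, and write $\lg\ ,\ \rg$ for the bilinear
intersection form.

Let $R$ be the class of the horizontal part of the fixed curve of $\iota$;
then $\lg R,F\rg=4$. Let $W\subset\H^2(Y,\R)$ be the span of the components
of the fibers. All these curves move with $a$. So $R$ and $W$ do not depend
on $a$, and they are of type $(1,1)$ on every $Y_a$.

Let $\xi_i\in\H^1(Y,T_Y)$ be the Kodaira--Spencer class of
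$\partial/\partial a_i$. For $\omega\in\H^{2,0}(Y)$, contraction gives a
class $\xi_i\cdot\omega\in\H^1(Y,\Omega^1_Y)=\H^{1,1}(Y)$. By Lemma
\ref{lm:inv},
$$
\H^{2,0}(Y)=\H^0(\P^1,\cO(p-1)).
$$
Let ${\rm ev}_i$ be evaluation at $a_i^0$, for some trivialization of
$\cO(p-1)$ at that point.

\begin{prop}\label{prop:rank-one}
For every $i$ there is a nonzero class $\eta_i\in\H^{1,1}(Y)$ such that
$$
\xi_i\cdot\omega={\rm ev}_i(\omega)\,\eta_i
\qquad\mbox{for all }\omega\in\H^{2,0}(Y).
$$
\end{prop}

{\em Proof.}
We let only $a_i$ vary. By a {\em lift} we mean a meromorphic section of
$T_{\cY}|_Y$ which projects to $\partial/\partial a_i$. The class $\xi_i$
is that of the extension
$$
0\ra T_Y\ra T_{\cY}|_Y\ra\cO_Y\ra 0 .
$$
So for an effective divisor $Z$, the image of $\xi_i$ in $\H^1(Y,T_Y(Z))$
vanishes if and only if there is a lift with poles bounded by $Z$.
Contraction with a form $\omega\ne 0$ is an isomorphism
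$T_Y({\rm div}\,\omega)\simeq\Omega^1_Y$. Therefore
\begin{equation}\label{eqn:lift}
\xi_i\cdot\omega=0\iff
\mbox{there is a lift with poles bounded by }{\rm div}\,\omega .
\end{equation}

Let $F_i$ be the fiber of $Y$ over $a_i^0$, with its multiplicities. We
first construct a lift $v_0$ with poles bounded by $F_i$. Outside the
closure of $\Delta_i'$ the family is a product, and this defines $v_0$
there. Over $\Delta_i$ we continue it as the lift which annihilates
functions coming from $\cE$. Let $(t,z)$ be local coordinates on $\cE$.
On the double cover, in the coordinates $(a_i,w,z)$ with $t=a_i+w^2$, we
have
$$
v_0=\frac{\partial}{\partial a_i}-\frac{1}{2w}\frac{\partial}{\partial w},
\qquad
(t-a_i)v_0=w^2\frac{\partial}{\partial a_i}
-\frac{w}{2}\frac{\partial}{\partial w}.
$$
The second field is holomorphic and invariant under the involution, and it
vanishes on the fixed locus. Hence it lifts to the blow-up and descends to
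a holomorphic field on the quotient. So the poles of $v_0$ are bounded by
$F_i$. Note also that ${\rm d}\varphi(v_0)=0$.

By (\ref{eqn:lift}), $\xi_i\cdot\omega=0$ whenever ${\rm ev}_i(\omega)=0$.
This proves the formula for some class $\eta_i$.

Suppose that $\eta_i=0$. Choose $\omega$ whose divisor $Z$ consists of
$p-1$ smooth fibers. By (\ref{eqn:lift}) there is a lift $v$ with poles
bounded by $Z$. Then ${\rm d}\varphi(v)$ is a section of
$$
(\varphi^*T_{\P^1})(Z)\simeq\varphi^*\cO(p+1),
$$
so it comes from a section $u$ of $\cO(p+1)$ on $\P^1$. We evaluate $u$
under the singular fibers.

The function $t-a_i$ on $\cY$ vanishes to order two along the divisor swept
out by the double component of $F_i$. On that component we thus have
$v(t)=v(a_i)=1$. Hence $u(a_i^0)\neq 0$.

Near any other singular fiber, $v-v_0$ is a holomorphic vector field on $Y$
with ${\rm d}\varphi(v-v_0)=u$. This fiber contains a critical point of
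$\varphi:Y\ra\P^1$, so $u$ vanishes under it. If $s$ is the number of
singular fibers of $Y$, we conclude that $s-1\le p+1$.

Near a general fiber, $v-v_0$ is holomorphic and projects to a nonzero
field on the base. Its flow identifies neighboring fibers, so the
$j$-invariant is constant. Hence there are no fibers of type $I_r$ or
$I_r^*$ with $r>0$, and every singular fiber has Euler number at most $10$.
At least $n$ of them have Euler number $6$. Therefore
$$
12(p+1)\le 10s-4n\le 10(p+2)-4n ,
$$
that is, $p+2n\le 4$. This contradicts (\ref{eqn:np}).

\begin{rem}
Tensors of rank one, attached to the ramification points of the classifying
map, also occur in Shepherd-Barron's work on the Torelli problem \cite{SB}.
A global argument is needed for $\eta_i\ne 0$, since infinitesimal Torelli
fails for certain isotrivial elliptic surfaces \cite{Kl}.
\end{rem}

\subsection{Algebraic classes}

\begin{prop}\label{prop:section}
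The set of $a\in{\cal A}$ such that $Y_a$ has a section not fixed by
$\iota$ is dense in ${\cal A}$ for the complex topology.
\end{prop}

{\em Proof.}
Since $a^0$ is arbitrary and $T$ is arbitrarily small, it is enough to find
one such $a\in T$. Let $\omega_1(a),\dots,\omega_p(a)$ be a holomorphic
frame of the bundle with fibers $\H^{2,0}(Y_a)$, and define
$$
\Phi:T\times\H^2(Y,\R)\ra\C^p,\qquad
\Phi(a,\lambda)=\big(\lg\lambda,\omega_j(a)\rg\big)_{j=1,\dots,p}.
$$
A real class $\lambda$ is of type $(1,1)$ on $Y_a$ exactly when
$\Phi(a,\lambda)=0$. By Griffiths' formula (\cite{V}, Chapter 10), the
derivative $\partial\omega_j/\partial a_i$ at $a^0$ is congruent to
$\xi_i\cdot\omega_j$ modulo $\H^{2,0}(Y)$. So for $\lambda$ of type $(1,1)$
on $Y$, Proposition \ref{prop:rank-one} gives
\begin{equation}\label{eqn:der}
\frac{\partial\Phi}{\partial a_i}(a^0,\lambda)=
\lg\lambda,\eta_i\rg\,\big({\rm ev}_i(\omega_j)\big)_{j=1,\dots,p}.
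\end{equation}

The class $R$ and the classes in $W$ stay of type $(1,1)$. By
(\ref{eqn:der}) they are orthogonal to every $\eta_i$. As $\eta_i\neq 0$
and $\lg R,F\rg\ne 0$, no $\eta_i$ is a multiple of $F$. The intersection
form on $\H^{1,1}(Y)$ is nondegenerate, so there is a real class
$\lambda_0\in\H^{1,1}(Y)$ with
$$
\lg\lambda_0,F\rg=0,\qquad \lg\lambda_0,\eta_i\rg\ne 0\quad(i=1,\dots,n).
$$
In particular $\lambda_0\notin W$.

A nonzero section of $\cO(p-1)$ cannot vanish at $n\ge p$ distinct points.
Hence the vectors (\ref{eqn:der}) for $\lambda=\lambda_0$ span $\C^p$. By
the implicit function theorem, the equation $\Phi(a,\lambda)=0$ has a
solution $a\in T$ for every $\lambda$ in a neighborhood of $\lambda_0$ in
$\H^2(Y,\R)$. Since $\Phi$ is linear in $\lambda$, the same holds for every
$\lambda$ in an open cone $\Lambda$ containing $\lambda_0$.

The hyperplane $F^{\perp}$ is rational and $W$ is closed. So there is an
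integral class $\lambda_1\in\Lambda\cap F^{\perp}$ which is not in $W$.
With $\mu$ as in Lemma \ref{lm:inv}, put $\lambda=\mu+N\lambda_1$. For a
sufficiently large integer $N$,
$$
\lambda\in\Lambda,\qquad \lg\lambda,F\rg=1,\qquad 4\lambda-R\notin W .
$$
Choose $a\in T$ with $\Phi(a,\lambda)=0$. By the Lefschetz theorem,
$\lambda$ is the class of a line bundle on $Y_a$. It has degree one on the
generic fiber, so its restriction to that fiber is $\cO(P)$ for a
$\C(t)$-point $P$.

If $\iota P=P$, then $4P$ is linearly equivalent to the fixed divisor of
$\iota$ on the generic fiber, both being equivalent to twice a fiber of the
double cover. Then $4\lambda-R$ is the class of a vertical divisor and lies
in $W$. This has been excluded, so $\iota P\ne P$.

\section{Multisections}

\subsection{Bisections}

{\em Proof of Theorem \ref{thm:bisection}.}
Write $f(x_0,x_1,t)$ for the homogenization of $f$ in $x$. A section of
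$Y_a$ not fixed by $\iota$ is given by polynomials $x_0,x_1,y$ in $t$ with
\begin{equation}\label{eqn:sol}
y^2=h_a(t)f(x_0,x_1,t),\qquad y\neq 0 .
\end{equation}
By Proposition \ref{prop:section}, solutions exist for a dense set of
$a\in{\cal A}$.

Given a solution, let $C$ be the smooth projective curve $w^2=h_a(t)$. It
has genus $g$. Let $\sigma$ be its involution over $\P^1$. The formula
$(t,w)\mapsto(x_0,x_1,y/w)$ defines a map $P:C\ra\cE$ over $\P^1$, and
$$
P\circ\sigma=\iota\circ P\neq P .
$$
So $P$ is birational onto a bisection.

The difference $Q=P-P\circ\sigma$ is a nonzero section of the Jacobian of
$\cE$ pulled back to $C$. It vanishes at the point of $C$ over $a_1$, where
the fiber is smooth. Torsion subschemes of an elliptic scheme in
characteristic zero are \'etale, so a nonzero torsion section cannot meet
the zero section in a smooth fiber. Hence $Q$ has infinite order. (This is
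the criterion of salient ramification from \cite{BT2}.) Different sets of
branch points give different bisections, so there are infinitely many.

Suppose that the fibration is defined over $\overline{\Q}$. The
N\'eron--Severi group does not change from $\overline{\Q}$ to $\C$, so we
may take $f\in\overline{\Q}[x,t]$. Fix a finite set
$\Sigma'\subset\overline{\Q}$ and a complex solution of (\ref{eqn:sol})
with all $a_i\notin\Sigma'$. For polynomials of the same degrees,
(\ref{eqn:sol}) together with the conditions $a\in{\cal A}$,
$a_i\notin\Sigma'$ defines a nonempty constructible set over
$\overline{\Q}$. This set has a $\overline{\Q}$-point. As $\Sigma'$ is
arbitrary, we get infinitely many $nt$-bisections over $\overline{\Q}$.

\begin{rem}\label{rem:avoid}
The proof shows that the branch points $a_i$ can be chosen outside any
given finite set.
\end{rem}

\begin{exam}
Sometimes a bisection is visible without Hodge theory. Let $\cE$ be the
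double cover $y^2=f(x,t)$ of $\P^1\times\P^1$ branched along a general
curve of bidegree $(4,6)$. Here $\chi=3$. The curves $x={\rm const}$ are
bisections of arithmetic genus $2$, and the nodal ones have genus $1$.
More generally, the graph of a rational function $x(t)$ of degree $e$
depends on $2e+1$ parameters and meets the branch curve in $4e+6$ points.
It takes exactly $2e+1$ tangencies to leave only four branch points.
\end{exam}

\subsection{Hyperbolic fibrations}

We adapt the variational method of Clemens and Ein \cite{Cl}, \cite{Ein}.
For rational curves, the following bound recovers the theorem of Ulmer
quoted in the introduction.

\begin{prop}\label{prop:genus}
Let $\chi\ge 3$, and let $\cE$ be the surface $y^2=x^3+Ax+B$ for a very
general pair $A\in\H^0(\P^1,\cO(4\chi))$, $B\in\H^0(\P^1,\cO(6\chi))$. Every
multisection of degree $d$ and genus $g$, other than the zero section,
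satisfies
$$
2g-2\ge(\chi-3)d .
$$
\end{prop}

{\em Proof.}
Multisections of Weierstrass surfaces fall into countably many algebraic
families. It suffices to prove the inequality for a family which dominates
the space of pairs $(A,B)$. Fix a general $A$, put
$V=\H^0(\P^1,\cO(6\chi))$, and let ${\cal X}\ra V$ be the family of
Weierstrass surfaces. After slicing, normalizing and shrinking, we obtain
an \'etale map $U\ra V$ with $U$ irreducible, a smooth proper family of
curves ${\cal C}\ra U$, and a map $\nu:{\cal C}\ra{\cal X}$ over $V$. On
each fiber $C$, the map $\nu$ is the normalization of a multisection of
degree $d$ and genus $g$ in a smooth surface $\cE$.

Both families are smooth over $V$. So the cokernel of ${\rm d}\nu$,
restricted to $C$, is the normal sheaf $\nu^*T_{\cE}/T_C$. Let ${\cal N}$
be the quotient of this sheaf by its torsion. Then
$$
\deg{\cal N}\le 2g-2-(\chi-2)d .
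$$
At a point of $\cE$ over $t$, we may keep the point fixed and vary $B$ in a
direction vanishing at $t$. These directions form the bundle
$$
M=\ker\big(V\otimes\cO_{\P^1}\ra\cO(6\chi)\big)\simeq\cO(-1)^{6\chi},
$$
and we get a map from the pullback of $M$ on $C$ to ${\cal N}$. If this map
is nonzero for some $C$, then $\deg{\cal N}\ge -d$ and we are done.

Assume that it always vanishes. Consider the rational map $(t,x,y)$ from
${\cal C}$ to the total space of $\cO(2\chi)\oplus\cO(3\chi)$. At a general
point, the kernel of its differential has dimension $6\chi$. Since
$\dim{\cal C}=6\chi+2$, the closure of its image is an irreducible surface
$S$.

The expression $y^2-x^3-Ax$ maps $S$ to the total space of $\cO(6\chi)$. It
sends each curve $C$ onto the graph of the corresponding $B$, so it is
dominant. Compactify the target to the ruled surface $\F=\F_{6\chi}$, with
negative section $E$ at infinity and fiber class $G$. Let
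$\overline{S}\ra\F$ be the normalization of $\F$ in the function field of
$S$. The graphs are the general members of the base point free system
$|E+6\chi G|$. By Bertini's theorem the preimage of a general graph is
smooth and irreducible. Hence it is $C$, and $\overline{S}\ra\F$ has degree
$d$.

Over a general fiber of $\F$, every component of the preimage has degree
$e\ge 2$. Indeed, a component of degree one would give an affine
$\C(s)$-point of $y^2=x^3+A_0x+s$ with $A_0\in\C$. But this is a rational
elliptic surface with a fiber $II^*$ at $s=\infty$, so its Mordell--Weil
group is trivial. By the Hurwitz formula, a component of degree $e$ has
total ramification at least $2e-2$. At most $e-1$ of it lies over $E$, so
at least $e-1\ge e/2$ lies elsewhere.

Let $\Gamma$ be the direct image of the ramification divisor, with the
component $E$ removed. We have shown that $\Gamma\cdot G\ge d/2$, and
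$\Gamma\cdot E\ge 0$. For a general graph the Hurwitz formula now gives
$$
2g-2=-2d+\Gamma\cdot(E+6\chi G)\ge(3\chi-2)d ,
$$
which is stronger than required.

\

{\em Proof of Theorem \ref{thm:hyp}.}
For $\chi\ge 4$, Proposition \ref{prop:genus} gives $g\ge 2$. This is the
first claim.

Let ${\cal J}$ be such a very general fibration. It is not isotrivial, and
it has $12\chi$ singular fibers. Its Tate--Shafarevich group is
$(\Q/\Z)^{b_2-\rho}$, where $b_2-\rho\ge 2p_g>0$ (cf.\ \cite{FM}, Section
1.5). Let $\cE$ be the torsor given by a class of prime order $\ell$. It
has no multiple fibers and the same geometric genus as ${\cal J}$.

Suppose that ${\cal M}\subset\cE$ is a multisection of degree $d$ and genus
$\le 1$. The map $e\mapsto[d\cdot e-{\cal M}\cap\cE_{\varphi(e)}]$ sends
${\cal M}$ onto a multisection of ${\cal J}$ of genus $\le 1$, hence onto
the zero section. So any two points of ${\cal M}$ in a general fiber differ
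by $d$-torsion. It is proved in \cite{BT3}, Section 3.4, that such torsion
multisections have genus $\ge 2$ on a non-isotrivial torsor with at least
four singular fibers, provided its order is a prime which is large in terms
of the monodromy group. Thus $\cE$ is strongly hyperbolic for large $\ell$.

\section{Density of rational points}

\subsection{Rational points}

We now work over number fields. The first step is the criterion of
\cite{BT1}, \cite{BT3}; we recall its proof for bisections.

\begin{lm}\label{lm:dense}
Let $P:C\ra\cE$ be the normalization of an $nt$-bisection, with everything
defined over a number field $L$. For all but finitely many $c\in C(L)$, the
fiber through $P(c)$ is smooth and has infinitely many $L$-points. In
particular, if $C$ has genus $\le 1$, then rational points on $\cE$ are
potentially dense.
\end{lm}

{\em Proof.}
Let $\sigma$ be the involution of $C$ over $\P^1$ and put
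$Q=P-P\circ\sigma$. By Merel's theorem \cite{Me}, there is an integer $m>0$
which kills the $L$-rational torsion of every elliptic curve over $L$. The
section $mQ$ is nonzero, so it vanishes at finitely many points. For any
other $c\in C(L)$ under a smooth fiber, the points $P(c)+jQ(c)$, $j\in\Z$,
are distinct $L$-points of that fiber. A curve of genus $\le 1$ acquires
infinitely many points over a finite extension of $L$. The Zariski closure
of the points of $\cE$ over that extension then contains infinitely many
fibers.

\

{\em Proof of Theorem \ref{thm:main}.}
Put $d=D\cdot F$. Every multiplicity $m_j$ divides $d$. By (\ref{eqn:can}),
the hypothesis reads
$$
d(\chi-2)+\sum_{j=1}^k\frac{d}{m_j}(m_j-1)\le\chi-1,\qquad d\ge 2 .
$$
If $\chi=1$, then $\cE$ has $p_g=q=0$ and Kodaira dimension $\le 0$. It is
either geometrically rational, in which case the claim is clear, or an
Enriques surface, to which \cite{BT1} applies. If $\chi=2$ and $k=0$, then
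$\cE$ is an elliptic K3 surface and \cite{BT3} applies.

If $\chi=2$ and $k>0$, the inequality forces $k=1$ and $d=m_1=2$. If
$\chi\ge 3$, it forces $\chi=3$, $k=0$ and $d=2$. In both cases
$\chi+k-2=1$. Theorem \ref{thm:bisection} gives an $nt$-bisection of genus
one over a number field, and Lemma \ref{lm:dense} finishes the proof.

\

{\em Proof of Corollary \ref{cor:weier}.}
The relatively minimal model has a section and $0\le\chi\le 3$. If
$\chi=0$, it is geometrically the product of an elliptic curve and $\P^1$,
and the claim is clear. Otherwise let $D$ be twice the zero section. Then
${\cal K}_{\cE}\cdot D=2(\chi-2)\le\chi-1$, and Theorem \ref{thm:main}
applies.

\begin{exam}
Let $E$ be an elliptic curve and $H:w^2=r(t)$ a curve of genus two over a
number field. The twist of $E$ by $r(t)$ is a surface as in Corollary
\ref{cor:weier}, with $\chi=3$. By Theorem \ref{thm:bisection} and Lemma
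\ref{lm:dense}, it has infinitely many fibers of positive rank over some
number field $L$. By Faltings' theorem, each class in $L^*/L^{*2}$ contains
$r(t)$ for only finitely many $t\in L$. So there are infinitely many
classes $\delta$ for which the twist $E^{\delta}$ has positive rank and the
twist $H^{\delta}$ has an $L$-point which is not a Weierstrass point. For
simultaneous twists of two elliptic curves, see \cite{KW}.
\end{exam}

\subsection{K3 surfaces}

{\em Proof of Theorem \ref{thm:k3}.}
Here $\chi=2$ and $k=0$. By Theorem \ref{thm:bisection} there is an
$nt$-bisection with normalization $C\simeq\P^1$ over a number field.

For the first claim, choose the coordinate $t$ so that the given fiber lies
over $\infty$. The function $t$ has at most two poles on $C$. After a
finite extension, it is therefore a Laurent polynomial in a coordinate $u$
on $C$. Choose a number field $L$ and a ring $\cO_L[1/N]$, $N\ge 2$, which
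contains the coefficients of this polynomial and over which $S\ra\P^1$ has
a projective model. The units $u$ of this ring give infinitely many points
of $C(L)$ with $t\in\cO_L[1/N]$. By Lemma \ref{lm:dense}, the $L$-points of
the corresponding fibers are Zariski dense in $S$. They are all integral on
the complement of $\varphi^{-1}(\infty)$, because their $t$-coordinates are
integral.

For the second claim, let $\psi:\P^1\ra\P^1$ have degree two. By Remark
\ref{rem:avoid} we may assume that $C\ra\P^1$ and $\psi$ have no common
branch point. Their fiber product is then a smooth connected curve of genus
one. It is the normalization of an $nt$-bisection on the relatively minimal
model of the pullback of $S$, and Lemma \ref{lm:dense} applies.

\end{document}
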